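\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\supp}{supp}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\bV}{\mathbb{V}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\DA}{\mathcal{D}(A)}
\newcommand{\bo}{\overline{\omega}}

\title{Small-time global null controllability of a fluid-rigid body interaction problem with slip or no-slip boundary conditions}
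\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider a rigid body moving in a viscous incompressible fluid inside a bounded planar domain. The control is a force supported in an arbitrarily small open subset of the fluid. We prove that, from any initial state and in any time, the fluid and the body can be brought exactly to rest, with the body at a prescribed position. In the meantime the body can be kept as close as we wish to a prescribed path. This removes all the smallness assumptions from a theorem of Djebour. The friction coefficients are arbitrary, the only exception being a frictionless disc, and the no-slip condition is allowed. Without the body, the proof gives the small-time global approximate and null controllability of the two-dimensional Navier--Stokes system with the no-slip condition. The main ingredient is a rearrangement of the vorticity by potential flows which are negligible near the boundary.
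\end{abstract}

\tableofcontents

\section{Introduction}

Let $\Omega\subset\R^2$ be a bounded connected open set of class $C^\infty$, and let $\cO$ be a non empty open set with $\overline{\cO}\subset\Omega$. The shape $\cS$ of the body is the closure of a bounded simply connected domain of class $C^\infty$, and its center of mass is the origin. For $q=(h,\theta)\in\R^2\times\R$ we put
\[
\cS_q=h+R_\theta\cS,\qquad \cF_q=\Omega\setminus\cS_q,\qquad
\cQ=\{q\in\R^3 : \cS_q\subset\Omega\setminus\overline{\cO}\},
\]
where $R_\theta$ is the rotation of angle $\theta$. For $q\in\cQ$ the fluid domain $\cF_q$ is connected, and $n$ denotes its outer unit normal. We write $a^\perp=(-a_2,a_1)$, $\nabla^\perp=(-\partial_2,\partial_1)$ and $\curl u=\partial_1u_2-\partial_2u_1$. We use the same notation for spaces of scalar and of vector functions.

The velocity $U$, the pressure $P$ and the position $q$ solve
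\begin{equation}\label{NS}
\left\{\begin{aligned}
&\partial_tU+(U\cdot\nabla)U-\nabla\cdot\mathbb{T}(U,P)=v1_{\cO},\qquad \nabla\cdot U=0\qquad\text{in }\cF_{q(t)},\\
&mh''=-\int_{\partial\cS_{q(t)}}\mathbb{T}(U,P)n\,d\Gamma,\qquad
J\theta''=-\int_{\partial\cS_{q(t)}}(x-h)^\perp\cdot\mathbb{T}(U,P)n\,d\Gamma.
\end{aligned}\right.
\end{equation}
Here $v$ is the control, $m,J,\nu$ are positive constants, $\mathbb{T}(U,P)=2\nu D(U)-PI$, and $D(U)$ is the symmetric part of $\nabla U$. With $U_\cS=h'+\theta'(x-h)^\perp$, the boundary conditions are
\begin{equation}\label{BC}
\left\{\begin{aligned}
U\cdot n&=0,& [2\nu D(U)n+\beta_\Omega U]_{\tan}&=0&&\text{on }\partial\Omega,\\
(U-U_\cS)\cdot n&=0,& [2\nu D(U)n+\beta_\cS(U-U_\cS)]_{\tan}&=0&&\text{on }\partial\cS_{q(t)}.
\end{aligned}\right.
\end{equation}
We allow $\beta_\Omega,\beta_\cS\in[0,\infty]$. An infinite coefficient stands for the no-slip condition, $U=0$ or $U=U_\cS$.

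Velocities are always extended to the body by their rigid part. Thus $U(t)\in\bH_{q(t)}$, where
\[
\bH_q=\{u\in L^2(\Omega):\ \nabla\cdot u=0,\quad u\cdot n=0\text{ on }\partial\Omega,\quad u=u_\cS:=\ell_u+k_u(x-h)^\perp\text{ in }\cS_q,\ (\ell_u,k_u)\in\R^3\}.
\]
Let $\bH^1_q$ be the space of $u\in\bH_q$ with $u|_{\cF_q}\in H^1(\cF_q)$. Let $\bV_q$ be the subspace of $\bH_q^1$ obtained by imposing the no-slip condition wherever the friction coefficient is infinite. The initial condition is
\begin{equation}\label{IC}
q(0)=q^0\in\cQ,\qquad U(0)=u^0\in\bV_{q^0},
\end{equation}
which includes $q'(0)=(\ell_{u^0},k_{u^0})$. By a \emph{strong solution} we mean a solution such that $q\in H^2(0,T)$ takes its values in $\cQ$ and, in the fluid, $U\in L^2_tH^2_x\cap C_tH^1_x\cap H^1_tL^2_x$ and $P\in L^2_tH^1_x$ (see Section~\ref{chg}). In particular there is no collision.

Our only further assumption is
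\begin{equation}\label{H}
\beta_\cS>0\quad\text{or}\quad\cS\text{ is not a disc}.
\end{equation}
It cannot simply be dropped: if $\cS$ is a disc centered at the origin and $\beta_\cS=0$, then $\theta'$ is constant. Here is our main result.

\begin{Theorem}\label{main}
Assume \eqref{H}. Let $T>0$, $\eta>0$, and let $\overline q\in C([0,T];\cQ)$ be a path from $q^0$ to $q_T$. For every $u^0\in\bV_{q^0}$ there exists $v\in L^2((0,T)\times\cO)$ such that \eqref{NS}--\eqref{IC} has a strong solution on $[0,T]$ satisfying
\[
U(T)=0,\qquad q(T)=q_T,\qquad q'(T)=0,\qquad \max_{[0,T]}|q-\overline q|\leq\eta.
\]
\end{Theorem}

Hence the positions at which the system can be brought to rest at time $T$ are exactly those of the connected component of $q^0$ in $\cQ$. On the way we prove the following.

\begin{Theorem}\label{approx}
Under the assumptions of Theorem~\ref{main}, let $u^1\in\bH_{q_T}$. There exists $v\in L^2((0,T)\times\cO)$ such that \eqref{NS}--\eqref{IC} has a strong solution on $[0,T]$ with
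\[
\|U(T)-u^1\|_{L^2(\Omega)}\leq\eta,\qquad \max_{[0,T]}|q-\overline q|\leq\eta.
\]
\end{Theorem}

The proofs also cover the fluid alone. In that case $\bH_q$ and $\bV_q$ are the usual spaces $\bH$ and $\bV$ of the Navier--Stokes theory.

\begin{Theorem}\label{lions}
Consider the Navier--Stokes system in $\Omega$ without a body, with the force $v1_\cO$ and with $\beta_\Omega\in[0,\infty]$. For every $T>0$ and $u^0\in\bV$, the set of states $U(T)$ obtained with $v\in L^2((0,T)\times\cO)$ contains $0$ and is dense in $\bH$.
\end{Theorem}

Strong solutions of the coupled system were constructed in \cite{Tak} for the no-slip condition and in \cite{Wang} for the Navier conditions. The known results on the null controllability of the fluid and the body together are local. For the no-slip condition we refer to \cite{BO,IT,RT} in dimension two and to \cite{BG} in dimension three. For the Navier conditions, Djebour \cite{Dj} reaches the final state of Theorem~\ref{main} when $\beta_\cS>0$ and $\|u^0\|_{H^1(\cF_{q^0})}+|q'(0)|+|q^0-q_T|$ is small. She lists the global problem among the possible extensions of her work.

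For large data, the closest result is that of Kolumb\'an \cite{K1}. He controls the position and the velocity of a body which is not a disc, in the whole plane, with Navier conditions and for sufficiently short times. The final velocity of the fluid is not controlled there, and the no-slip case is stated as an open problem. The motion of the body has also been controlled in a perfect fluid \cite{GKS1,GKS2} and in a stationary Stokes flow \cite{K2}.

For the fluid alone with the no-slip condition, global controllability is a question of J.-L.~Lions \cite{Lions}. Coron \cite{Cor} proved approximate controllability in a weak sense for Navier conditions, and Coron and Fursikov \cite{CF} treated surfaces without boundary. Coron, Marbach and Sueur \cite{CMS} proved small-time global null controllability for Navier conditions, in dimensions two and three, when the control meets each component of the boundary; see also \cite{LSZ}. The no-slip result of \cite{CMSZ} concerns a rectangle and uses an additional small force distributed in the domain. Theorem~\ref{lions} answers the question of Lions in dimension two for interior controls. To our knowledge this case was open.

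As in Coron's return method \cite{Cor}, we carry the vorticity to $\cO$ in a short time $\varepsilon$ by a large flow $V$ which is potential outside $\cO$. Such a flow usually creates a boundary layer, which is the main difficulty in \cite{CMS,CMSZ,K1}. We cut the vorticity into small squares and translate them one at a time. By Runge's theorem, the flow which translates one square can be made as small as we wish on the other squares and near the whole boundary. Runge's theorem was used to construct control flows in \cite{GH}, and recently for point vortices in \cite{AHY}. Translations through the control region are used on the torus in \cite{NR}.

The new point is that the accuracy of the Runge approximation is chosen \emph{after} $\varepsilon$. We then have no useful bound on $V$ between the squares, so we use only estimates in which its size does not appear. There are two: a local enstrophy estimate, and the equation tested against fields which vanish on the support of $V$. The first one is specific to dimension two. The method gives no bound on the cost of the control.

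Sections~\ref{prel} and \ref{chg} contain the functional setting. We construct $V$ in Section~\ref{transport} and use it in Section~\ref{short} to change the velocity almost instantaneously. Theorem~\ref{approx} is proved in Section~\ref{secapprox}. Since \cite{Dj} does not cover all our boundary conditions, we prove the local result that we need in Sections~\ref{lin} and \ref{fix}, using an observability estimate established in the appendix. Theorems~\ref{main} and \ref{lions} are deduced at the end of Section~\ref{fix}.

\section{Preliminaries}\label{prel}

For $q\in\cQ$ we define, on $\bH_q$ and on $\bV_q$ respectively,
\begin{gather*}
\langle u,\varphi\rangle_q=\int_{\cF_q}u\cdot\varphi+m\,\ell_u\cdot\ell_\varphi+Jk_uk_\varphi,\\
a_q(u,\varphi)=2\nu\int_{\cF_q}D(u):D(\varphi)+\beta_\Omega\int_{\partial\Omega}u\cdot\varphi+\beta_\cS\int_{\partial\cS_q}(u-u_\cS)\cdot(\varphi-\varphi_\cS).
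\end{gather*}
Terms with an infinite coefficient are omitted. By Korn's inequality, $a_q$ defines a self-adjoint operator $\mathcal A_q\geq0$ on $\bH_q$ with compact resolvent. Its domain consists of the $u\in\bV_q$ which are $H^2$ in $\cF_q$ and satisfy \eqref{BC}, and
\begin{equation}\label{Aform}
\langle\mathcal A_qu,\varphi\rangle_q=-\nu\int_{\cF_q}\Delta u\cdot\varphi+2\nu\int_{\partial\cS_q}D(u)n\cdot\varphi_\cS\qquad(\varphi\in\bH_q).
\end{equation}
We refer to \cite{Tak,Wang}. Regularity is a local matter and each boundary component carries a single type of condition, so mixed cases are covered as well.

We now fix $q_0=(h_0,\theta_0)\in\cQ$ and write $\cF$, $\bH$, $\bH^1$, $\bV$, $\langle\cdot,\cdot\rangle$, $a$, $A$ for the objects associated with $q_0$. The norm of $\bH$ is $\|\cdot\|$, and
\[
\|u\|_{\bH^1}=\|u\|+\|\nabla u\|_{L^2(\cF)},\qquad |u|_s=\|(I+A)^su\|\quad(s\in\R).
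\]
On $\bV$ the norms $|\cdot|_{1/2}$ and $\|\cdot\|_{\bH^1}$ are equivalent. If $Au=f$, then $u$ solves a Stokes system in $\cF$ with force $f$ and with smooth boundary data determined by $u_\cS$. Elliptic regularity \cite{ADN,BdV} and interpolation give the first of the following inequalities, and Sobolev's embedding gives the other two:
\begin{equation}\label{sob}
\|u\|_{H^{2s}(\cF)}\leq C_s|u|_s\quad(s\geq0),\qquad \|u\|_{L^3(\Omega)}\leq C|u|_{1/6},\qquad \|u\|_{W^{1,3}(\cF)}\leq C|u|_{2/3}.
\end{equation}
We also use the classical div-curl estimate: if $u\in\bH$ and $\curl u\in H^j(\cF)$, with $j=0$ or $1$, then
\begin{equation}\label{divcurl}
\|u\|_{H^{j+1}(\cF)}\leq C\big(\|\curl u\|_{H^j(\cF)}+\|u\|\big).
\end{equation}

Extended by zero, any $\varphi\in\bH$ is divergence free in $\R^2$. Hence $\varphi=\nabla^\perp\psi_\varphi$ for a unique compactly supported $\psi_\varphi$, and $\|\psi_\varphi\|_{H^1}\leq C\|\varphi\|$. For a vector field $g$ and a scalar function $\omega$ in $L^2(\cF)$, we define $\bP g$ and $K\omega$ in $\bH$ by
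\[
\langle\bP g,\varphi\rangle=\int_\cF g\cdot\varphi,\qquad \langle K\omega,\varphi\rangle=-\int_\cF\omega\,\psi_\varphi\qquad(\varphi\in\bH).
\]
Taking $\psi_\varphi\in C_c^\infty(\cF)$ shows that $\curl K\omega=\omega$ in $\cF$. By \eqref{divcurl} and an integration by parts,
\begin{equation}\label{K}
\|K\omega\|_{\bH^1}\leq C\|\omega\|_{L^2(\cF)},\qquad K\curl g=\bP g\quad\text{if }g\in H^1\text{ has compact support in }\cF.
\end{equation}
Finally, let $\cN_q=\{\varphi\in\bH_q:\varphi=0\text{ in }\cF_q\}$ and $\cN=\cN_{q_0}$.

\begin{Lemma}\label{kernel}
The closure of $\bP C_c^\infty(\cF)$ in $\bH$ is $\cN^\perp$. If $\cS_{q_0}$ is a disc of center $c$, then $\cN$ is spanned by $(x-c)^\perp1_{\cS_{q_0}}$. Otherwise $\cN=\{0\}$. Moreover, under \eqref{H},
\begin{equation}\label{uc}
\|u\|\leq C\big(\|\curl u\|_{H^1(\cF)}+\|u\|_{L^2(\cO)}\big)\qquad(u\in\DA).
\end{equation}
\end{Lemma}

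\begin{proof}
The first claim follows from the definition of $\bP$. The elements of $\cN$ correspond to the rigid fields tangent to $\partial\cS_{q_0}$. The flow of such a field preserves this closed curve. If the field is not zero, it is therefore a rotation, and the curve is a circle around its center.

If \eqref{uc} were false, \eqref{divcurl} and compactness would give $u\in\DA$ with $\|u\|=1$, $\curl u=0$ in $\cF$ and $u=0$ in $\cO$. This $u$ is harmonic in $\cF$, so $u\in\cN$. Then $\cS$ is a disc, so $\beta_\cS>0$, and \eqref{BC} gives $u_\cS=0$ on $\partial\cS_{q_0}$. Thus $u=0$, a contradiction.
\end{proof}

In the next lemma, $Y$ need not satisfy the no-slip condition.

\begin{Lemma}\label{semi}
For $0<t\leq1$ and $Y\in\bH^1$,
\[
|Ae^{-tA}Y|_{1/6}\leq Ct^{-11/12}\|Y\|_{\bH^1},\qquad |e^{-tA}Y-Y|_{1/6}\leq Ct^{1/12}\|Y\|_{\bH^1},\qquad |Y|_{1/6}\leq C\|Y\|_{\bH^1}.
\]
\end{Lemma}

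\begin{proof}
We use Kato's corrector \cite{Kato}. Assume $\|Y\|_{\bH^1}=1$. Let $\Gamma$ be a component of $\partial\cF$ and $d$ the distance to $\Gamma$. Put $Y_\Gamma=Y_\cS$ if $\Gamma=\partial\cS_{q_0}$, and $Y_\Gamma=0$ otherwise. In a collar of $\Gamma$ in $\cF$ we have $Y-Y_\Gamma=\nabla^\perp\phi$, with $\phi=0$ on $\Gamma$ and $\|\phi\|_{H^2}\leq C$. For small $\kappa$, the trace and Poincar\'e inequalities give
\[
\|\nabla\phi\|_{L^2(d<\kappa)}\leq C\kappa^{1/2},\qquad\|\phi\|_{L^2(d<\kappa)}\leq C\kappa^{3/2}.
\]
Let $\vartheta\in C_c^\infty([0,1))$ equal $1$ near $0$. Subtracting $\nabla^\perp(\vartheta(d/\kappa)\phi)$ from $Y$ in each collar, we obtain $Y_\kappa\in\bV$ with $\|Y-Y_\kappa\|\leq C\kappa^{1/2}$ and $|Y_\kappa|_{1/2}\leq C\kappa^{-1/2}$. By the spectral theorem,
\[
|Ae^{-tA}Y|_{1/6}\leq Ct^{-7/6}\kappa^{1/2}+Ct^{-2/3}\kappa^{-1/2}.
\]
Taking for $\kappa$ a small multiple of $\sqrt t$ gives the first estimate. The second follows by integration in time, and the third follows from the second with $t=1$.
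\end{proof}

\section{Change of variables}\label{chg}

Let $\cU$ be any open neighborhood of $\cS_{q_0}$ with $\overline\cU\subset\Omega\setminus\overline\cO$. Take $\lambda\in C_c^\infty(\cU;[0,1])$ equal to $1$ near $\cS_{q_0}$, and let $\Sigma\subset\cF$ be the closure of $\{0<\lambda<1\}$. For $q$ in a small open ball $\cB$ centered at $q_0$, we set
\[
X_q(y)=y+\lambda(y)\big(h+R_{\theta-\theta_0}(y-h_0)-y\big),\qquad
\cT_qw=\Big(\frac{\nabla X_q\,w}{\det\nabla X_q}\Big)\circ X_q^{-1}.
\]
The map $X_q$ is a diffeomorphism of $\Omega$ sending $\cS_{q_0}$ onto $\cS_q$. It is the identity outside $\cU$, and it is locally a rigid motion outside $\Sigma$. Since $\cT_q\nabla^\perp\psi=\nabla^\perp(\psi\circ X_q^{-1})$, the operator $\cT_q$ maps $\bH$, $\bV$, $\DA$, $\cN$ onto the corresponding spaces at $q$. On $L^2(\Omega)$, the operators $\cT_q^{\pm1}$ are strongly continuous in $q$, and their norms tend to $1$ as $q\to q_0$.

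We call this construction a \emph{chart} centered at $q_0$, and we denote by $\cB'$ the closed ball concentric with $\cB$ of half its radius. For an interval $I$ let
\[
\cE(I)=L^2(I;\DA)\cap C(\overline I;\bV)\cap H^1(I;\bH).
\]
The regularity required of a strong solution is that, locally in time and in a chart, $w=\cT_q^{-1}U$ belongs to $\cE(I)$. Strong solutions can be concatenated.

Put $\dot q(w)=(R_{\theta-\theta_0}\ell_w,k_w)$ and define, for $\varphi\in\bH$,
\begin{gather*}
\langle M_qw,\varphi\rangle=\langle\cT_qw,\cT_q\varphi\rangle_q,\qquad
\langle A_qw,\varphi\rangle=\langle\mathcal A_q\cT_qw,\cT_q\varphi\rangle_q,\\
\langle B_q(w,z),\varphi\rangle=\int_{\cF_q}\big(\dot q(w)\cdot\partial_q(\cT_qz)+(\cT_qw\cdot\nabla)\cT_qz\big)\cdot\cT_q\varphi+mk_w\,\ell_z^\perp\cdot\ell_\varphi.
\end{gather*}
Consider \eqref{NS}--\eqref{BC} with $v1_\cO$ replaced by a force $F$ which vanishes in $\cU$. Multiplying the equations by $\cT_q\varphi$ and using \eqref{Aform}, we obtain
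\begin{equation}\label{abs}
M_qw'+A_qw+B_q(w,w)=\bP F,\qquad q'=\dot q(w).
\end{equation}
Conversely, \eqref{abs} implies the original system. Test fields vanishing in the body give the pressure by de Rham's theorem, and the other test fields then give Newton's laws.

After the substitution $x=X_q(y)$, the operators $M_q$, $A_q$, $B_q$ are given by differential expressions whose coefficients are smooth in $(q,y)$. In particular
\begin{equation}\label{M}
M_qw=w+\bP(G_qw),\qquad G_q=\frac{(\nabla X_q)^*\nabla X_q}{\det\nabla X_q}-I,\qquad \supp G_q\subset\Sigma,\qquad\|G_q\|_{C^1}\leq C|q-q_0|.
\end{equation}
For $w,z,\varphi\in\DA$ we have
\begin{gather}
\|(A_q-A)w\|\leq C|q-q_0|\,|w|_1,\qquad
|\langle(A_q-A)w,\varphi\rangle|\leq C|q-q_0|\,\|w\|_{H^1(\Sigma)}\|\varphi\|_{H^1(\Sigma)},\label{Aq}\\
\|B_q(w,z)\|\leq C\|w\|^{1/2}|w|_{1/2}^{1/2}|z|_{1/2}^{1/2}|z|_1^{1/2},\label{B1}\\
|\langle B_q(w,\varphi),w\rangle|\leq C\|w\|_{L^3(\Omega)}^2\big(\|\varphi\|+\|\varphi\|_{W^{1,3}(\cF)}\big).\label{B2}
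\end{gather}
The second estimate in \eqref{Aq} holds because $a_q(\cT_qw,\cT_q\varphi)-a(w,\varphi)$ is an integral over $\Sigma$. Estimates \eqref{B1} and \eqref{B2} follow from the inequalities of H\"older and Ladyzhenskaya, and $\partial_qB_q$ also satisfies \eqref{B1}. We take $\cB$ so small that $\frac12\leq M_q\leq2$ and $\langle A_qw,w\rangle+\|w\|^2\geq\frac12|w|_{1/2}^2$.

The Reynolds transport formula reads
\begin{equation}\label{rey}
\langle(\dot q(w)\cdot\partial_qM_q)z,\varphi\rangle=\langle B_q(w,z),\varphi\rangle+\langle B_q(w,\varphi),z\rangle.
\end{equation}
Consequently, a solution of \eqref{abs} satisfies
\begin{align}
\frac{d}{dt}\langle M_qw,\varphi\rangle+\langle A_qw,\varphi\rangle&=\langle B_q(w,\varphi),w\rangle+\int_\cF F\cdot\varphi\qquad(\varphi\in\DA),\label{weak}\\
\frac12\frac{d}{dt}\langle M_qw,w\rangle+\langle A_qw,w\rangle&=\int_\cF F\cdot w.\label{energy}
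\end{align}
We set $\cX(q,w)=-M_q^{-1}(A_qw+B_q(w,w))$. The next statement is a variant of the existence results of \cite{Tak,Wang}, with lower order terms added.

\begin{Proposition}\label{cauchy}
If $\cB$ is small enough, the following holds. Let $F=f+b_1w+b_2\curl w$, where $f\in L^2((0,T)\times\Omega)$, the matrix field $b_1$ and the vector field $b_2$ are bounded, and all three vanish in $\cU$. For $q(0)\in\cB$ and $w(0)\in\bV$, system \eqref{abs} has a unique maximal strong solution with $q\in\cB$. It is defined on $[0,T]$ unless $q$ leaves every compact subset of $\cB$.
\end{Proposition}

\begin{proof}
Write the equation as
\begin{equation}\label{pert}
w'+Aw=(A-M_q^{-1}A_q)w-M_q^{-1}B_q(w,w)+M_q^{-1}\bP F.
\end{equation}
The left hand side has maximal regularity in $\cE(0,\tau)$, uniformly for $\tau\leq1$. On a fixed ball of $\cE(0,\tau)$, the map $w\mapsto q\in C([0,\tau])$ has Lipschitz constant $O(\tau)$. By \eqref{M}--\eqref{B1}, the right hand side is then Lipschitz with values in $L^2(0,\tau;\bH)$, with constant $C\operatorname{diam}\cB+O(\tau^{1/4})$. The contraction principle gives a unique local solution.

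Next, \eqref{energy} and Gronwall's lemma bound $w$ in $L^\infty(\bH)\cap L^2(\bV)$. Multiplying \eqref{pert} by $(I+A)w$ gives
\[
\frac{d}{dt}|w|_{1/2}^2+|w|_1^2\leq C\big(1+\|w\|^2|w|_{1/2}^2\big)|w|_{1/2}^2+C\|f\|_{L^2}^2.
\]
Hence $w$ is bounded in $\cE$ on its interval of existence, and it can be continued as long as $q$ stays in a compact subset of $\cB$.
\end{proof}

\section{Transport of the vorticity by potential flows}\label{transport}

This section takes place in the fixed domain $\cF$. Note that the next statement contains no bound on $V$, $\Pi$ or $E_c$.

\begin{Proposition}\label{flows}
Let $\omega_0\in L^2(\cF)$, let $g\in C_c^\infty(\cF)$ be a vector field, and let $\eta>0$. There exist $\chi_0\in C_c^\infty(\cF)$ and $C_0>0$ with the following property. For every $\varepsilon\in(0,1)$ there are smooth functions $\bo,\Pi$ and smooth vector fields $f,V,E_c,E_b$ on $[0,\varepsilon]\times\cF$, supported in $\supp\chi_0$, such that:
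\begin{itemize}
\item[(i)] $\nabla\cdot V=0$, $V(0)=V(\varepsilon)=0$, $V=\nabla\Pi+E_c+E_b$, and $f,E_c$ are supported in $\cO$;
\item[(ii)] $\|\bo(0)-\omega_0\|_{L^2(\cF)}\leq\eta$ and $\|\bo(\varepsilon)-\bo(0)-\curl g\|_{L^2(\cF)}\leq\eta$;
\item[(iii)] with $e=\curl E_b$, we have everywhere
\begin{gather*}
|\bo|+|\nabla\bo|+|\partial_t\bo+V\cdot\nabla\bo-\nu\Delta\bo-\curl f|\leq C_0,\\
|\nabla e|+|\partial_te+V\cdot\nabla e-\nu\Delta e|\leq C_0.
\end{gather*}
\end{itemize}
\end{Proposition}

\begin{proof}
\textbf{Step 1: A grid.}
Let $\cO_0$ be an open disc with $\overline{\cO_0}\subset\cO$. Choose a compact connected set $K_0\subset\cF$ containing $\overline{\cO_0}\cup\supp g$ and such that $\|\omega_0\|_{L^2(\cF\setminus K_0)}<\eta$. Take a fine square grid, and call \emph{cells} its closed squares which meet $K_0$. If the mesh is small, all cells lie in $\cF$ and one of them, $Q_*$, lies in $\cO_0$. Two cells are \emph{adjacent} if they share a side. The adjacency graph is connected, because $K_0$ is connected and all the squares containing a given point of $K_0$ are cells in the same component of the graph.

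Let $\mathcal G$ be a connected open neighborhood of the union of the cells with $\overline{\mathcal G}\subset\cF$. Let $\chi_0\in C_c^\infty(\cF)$ equal $1$ near $\overline{\mathcal G}$.

Since $\int\curl g=0$, by density there are smooth functions $\bo^0,\bo^1$, compactly supported in the union of the interiors of the cells, such that
\[
\|\bo^0-\omega_0\|_{L^2(\cF)}\leq\eta,\qquad\|\bo^1-\bo^0-\curl g\|_{L^2(\cF)}\leq\eta,\qquad\int\bo^0=\int\bo^1.
\]
Let $\rho>0$ be small, so that their supports are at distance at least $3\rho$ from the grid lines. If $Q$ is a cell or the union of two adjacent cells, let $Q^-$ be the closed rectangle of points at distance at least $2\rho$ from $\R^2\setminus Q$. Let $D_1,D_2$ be the closed discs of radius $\rho$ centered at two distinct vertices $z_1,z_2$ of $Q_*$. For small $\rho$ they are disjoint and contained in $\cO_0$. They meet none of the rectangles $Q^-$. Fix a smooth $\omega_*$ of integral $1$, supported in the interior of $D_1$.

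\textbf{Step 2: A finite sequence of moves.}
A \emph{configuration} is a function $\mu\omega_*+\sum_Q\omega_Q$, where $\mu\in\R$ and, for each cell $Q$, $\omega_Q$ is smooth and supported in the interior of $Q^-$. The cell $Q$ is \emph{empty} if $\omega_Q=0$. We use two kinds of moves between configurations, each parametrized by $s\in[0,1]$.
\begin{itemize}
\item A \emph{slide} replaces $\omega_Q$ by $\omega_Q(\cdot-sb)$, where $Q'=Q+b$ is an empty cell adjacent to $Q$. The moving piece stays in the interior of $(Q\cup Q')^-$.
\item An \emph{exchange} adds $s\curl f_0$, where $f_0\in C_c^\infty(\cO_0)$.
\end{itemize}
The reverse of a move is a move of the same kind.

Every function of $C_c^\infty(\cO_0)$ with zero integral is of the form $\curl f_0$. Applying this to $(\int\omega_{Q_*})\omega_*-\omega_{Q_*}$, we can empty $Q_*$ by an exchange. Once $Q_*$ is empty, take a non empty cell closest to $Q_*$ in the graph. The other cells on a shortest path from it to $Q_*$ are empty, so we can slide its content to $Q_*$ and empty $Q_*$ again. After finitely many moves, $\bo^0$ has become $(\int\bo^0)\omega_*$. The same holds for $\bo^1$, which has the same integral. Hence a finite sequence of moves, independent of $\varepsilon$, leads from $\bo^0$ to $\bo^1$.

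Divide $[0,\varepsilon]$ into equal intervals, one for each move. On each of them perform the move with a smooth parameter $s(t)$ going from $0$ to $1$, constant near the endpoints, and such that $|s'|\leq C\varepsilon^{-1}$ and $|s''|\leq C\varepsilon^{-2}$. This defines $\bo$. It satisfies (ii), and $\bo(t)$ is bounded in $C^2$ independently of $t$ and $\varepsilon$. During an exchange we take $f=s'f_0$ and $V=E_c=E_b=0$, $\Pi=0$. Then (i) and (iii) hold on that interval.

\textbf{Step 3: The flow of a slide.}
Identify $\R^2$ with $\mathbb C$. In the Riemann sphere $\widehat{\mathbb C}$ consider the compact set
\[
K_1=(\widehat{\mathbb C}\setminus\mathcal G)\cup D_1\cup(Q\cup Q')^-\cup\bigcup_{Q''\neq Q,Q'}(Q'')^-.
\]
This is a disjoint union. Its complement is the connected open set $\mathcal G$ with finitely many disjoint closed rectangles and a closed disc removed. The complement is therefore connected, and it contains $z_2$. By Runge's theorem, every function holomorphic near $K_1$ is a uniform limit on $K_1$ of polynomials in $1/(z-z_2)$. All derivatives converge on compact subsets of the interior of $K_1$.

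Apply this to the function equal to $\overline b z$ near $(Q\cup Q')^-$ and to $0$ near the rest of $K_1$. Writing the approximation as $\phi-i\psi$, we obtain real functions which are smooth on $\R^2\setminus\{z_2\}$, satisfy $\nabla\phi=\nabla^\perp\psi$, and are such that
\begin{itemize}
\item $|\nabla\phi-b|\leq\varepsilon^2$ on the set swept by the support of the moving piece;
\item $|\nabla\phi|\leq\varepsilon^2$ on the supports of the other pieces and of $\omega_*$;
\item $\phi$, $\psi$ and their derivatives up to order three are bounded by $\varepsilon^2$ on $\supp\nabla\chi_0$.
\end{itemize}
Let $\chi_*$ be smooth, supported in $D_2$ and equal to $1$ near $z_2$. During the slide we take $f=0$ and
\begin{align*}
V&=s'\,\nabla^\perp\big((\chi_0-\chi_*)\psi\big),&\Pi&=s'\,(\chi_0-\chi_*)\phi,\\
E_b&=s'\,(\psi\nabla^\perp\chi_0-\phi\nabla\chi_0),&E_c&=-s'\,(\psi\nabla^\perp\chi_*-\phi\nabla\chi_*).
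\end{align*}
Then (i) holds. On the support of $\bo$ we have $V=s'\nabla\phi$, so $|\partial_t\bo+V\cdot\nabla\bo|\leq C\varepsilon$. The function $e$ is supported in $\supp\nabla\chi_0$, where $|V|+|\nabla e|+|\Delta e|\leq C\varepsilon$ and $|\partial_te|\leq C$. This proves (iii).
\end{proof}

\section{Control of the velocity in short time}\label{short}

For $q_0\in\cQ$ and $u^0\in\bV_{q_0}$, let $\mathcal I(q_0,u^0)$ be the set of $u^1\in\bH_{q_0}$ with the following property. For every $\eta>0$ there exist $t_1\in(0,\eta]$, a control $v\in L^2((0,t_1)\times\cO)$ and a strong solution starting from $(q_0,u^0)$ such that
\[
\max_{[0,t_1]}|q-q_0|\leq\eta,\qquad\|U(t_1)-u^1\|_{L^2(\Omega)}\leq\eta.
\]
This set is closed in $\bH_{q_0}$.

\begin{Proposition}\label{jump}
We have $u^0+\cN_{q_0}^\perp\subset\mathcal I(q_0,u^0)$.
\end{Proposition}

\begin{proof}
By Lemma~\ref{kernel}, it is enough to treat $u^1=u^0+\bP g$ with $g\in C_c^\infty(\cF)$. Fix $\eta\in(0,1)$ and apply Proposition~\ref{flows} with $\omega_0=\curl u^0|_\cF$. Then make the following choices, all independent of $\varepsilon$.
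\begin{itemize}
\item Take $\chi\in C_c^\infty(\cF;[0,1])$ equal to $1$ near $\supp\chi_0$.
\item Take a chart centered at $q_0$ with $\overline\cU\cap\supp\chi=\emptyset$.
\item Take $\chi_1\in C_c^\infty(\cF;[0,1])$ equal to $1$ on an open set $\mathcal G_1\supset\Sigma\cup\supp\chi$.
\item Shrink $\cB$ so that, for $q\in\cB$, a fixed neighborhood of $\supp\chi_1$ lies in $\cF_q$, and $X_q(\Sigma)$ lies in a fixed compact subset of $\mathcal G_1$.
\end{itemize}

\textbf{Step 1: Definition of the control.}
For a smooth field $E$, put
\[
\mathcal R(E)=\partial_tE-\nu\nabla^\perp\curl E+(\curl E)(u+V)^\perp.
\]
Let $(u,p,q)$ be the maximal solution of \eqref{NS}--\eqref{BC} starting from $(q_0,u^0)$, with $v1_\cO$ replaced by
\begin{equation}\label{force}
F=f-\omega V^\perp-\mathcal R(E_b),\qquad\omega=\curl u.
\end{equation}
Write $u=\cT_qw$. The force $F$ is supported in $\supp\chi_0$, where $u=w$, so this solution is given by Proposition~\ref{cauchy}.

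Set $U=u+V$ and $P=p-\partial_t\Pi-u\cdot V-|V|^2/2$. We have $\Delta V=\nabla^\perp\curl V$, $\curl V=\curl E_c+\curl E_b$ and
\[
(U\cdot\nabla)U=(u\cdot\nabla)u+\omega V^\perp+(\curl V)(u+V)^\perp+\nabla\big(u\cdot V+|V|^2/2\big).
\]
Therefore
\[
\partial_tU+(U\cdot\nabla)U-\nu\Delta U+\nabla P=f+\mathcal R(E_c)=:v.
\]
The field $v$ is supported in $\cO$ and is square integrable on compact intervals of existence. Near $\partial\cF_{q(t)}$ we have $(U,P)=(u,p)$. Hence $(U,P,q)$ is a strong solution of \eqref{NS}--\eqref{BC} with control $v$. Since $V(0)=V(\varepsilon)=0$, it remains to study $u$.

By \eqref{K} and Lemma~\ref{semi}, there is $c_0$, independent of $\eta$ and of the choices above, such that $|K\gamma|_{1/6}\leq c_0\|\gamma\|_{L^2(\cF)}$ for all $\gamma$. Put
\[
C_*=|u^0|_{1/6}+c_0\big(2C_0|\Omega|^{1/2}+3\big)+2.
\]
In Steps 2 and 3 we work on any interval $[0,t_*]\subset[0,\varepsilon]$ on which the solution exists and satisfies
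\begin{equation}\label{boot}
|w(t)|_{1/6}\leq C_*.
\end{equation}
The constants $C$ may depend on $\eta$, $C_*$ and the cut-off functions, but not on $\varepsilon$ or $t_*$. By \eqref{sob} and \eqref{abs},
\begin{equation}\label{L3}
\|w\|_{L^3(\Omega)}+\|u\|_{L^3(\Omega)}\leq C,\qquad|q-q_0|\leq C\varepsilon.
\end{equation}

\textbf{Step 2: The vorticity away from the boundary.}
Let $\mathcal L=\partial_t+(u+V)\cdot\nabla-\nu\Delta$. Taking the curl of the equation for $u$ gives $\mathcal L\omega=\curl f-\mathcal Le$ near $\supp\chi_1$. Set $\zeta=\chi_1^4\omega-\bo$. Since $\chi_1=1$ near the supports of $V$, $f$, $e$ and $\bo$, we find
\begin{equation}\label{zeta}
\mathcal L\zeta=r+\omega\,u\cdot\nabla(\chi_1^4)+\nu\omega\Delta(\chi_1^4)-2\nu\nabla\cdot\big(\omega\nabla(\chi_1^4)\big),\qquad r=\curl f-\mathcal L\bo-\mathcal Le.
\end{equation}
By Proposition~\ref{flows}(iii), $|r|\leq C(1+|u|)$.

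The function $\zeta$ is supported in $\supp\chi_1$ and belongs to $L^2_tH^1_x\cap H^1_tH^{-1}_x$, so we may multiply \eqref{zeta} by $\zeta$. The transport term disappears because $u+V$ is divergence free. Put $Z=\|\nabla\zeta\|_{L^2}$, so that $\|\zeta\|_{L^2}+\|\zeta\|_{L^6}\leq CZ$. Using $|\nabla(\chi_1^4)|+|\Delta(\chi_1^4)|\leq C\chi_1^2$ and H\"older's inequality with exponents $2,3,6$, we get
\[
\frac12\frac d{dt}\|\zeta\|_{L^2}^2+\nu Z^2\leq CZ+C\big(1+\|u\|_{L^3}\big)\|\chi_1^2\omega\|_{L^2}\,Z.
\]
Moreover,
\[
\|\chi_1^2\omega\|_{L^2}^2=\int\omega\,(\zeta+\bo)=-\int u\cdot\nabla^\perp(\zeta+\bo)\leq C(1+Z).
\]
The right hand side of the differential inequality is thus at most $C(1+Z)^{3/2}$, and so $\frac d{dt}\|\zeta\|_{L^2}^2\leq C$. Since $\zeta(0)=\chi_1^4(\omega_0-\bo(0))$, for small $\varepsilon$ we obtain
\begin{equation}\label{zsmall}
\|\zeta(0)\|_{L^2}\leq\eta,\qquad\|\zeta(t)\|_{L^2}\leq2\eta.
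\end{equation}
In particular $\omega$ is bounded in $L^2(\mathcal G_1)$. The interior div-curl estimate and \eqref{L3} then give
\begin{equation}\label{H1loc}
\|w(t)\|_{H^1(\Sigma\cup\supp\chi)}\leq C.
\end{equation}

\textbf{Step 3: The velocity in the whole domain.}
For $\varphi\in\DA$, put $\widetilde\varphi=\varphi-\nabla^\perp(\chi\psi_\varphi)$. This field belongs to $\DA$, vanishes on $\supp\chi_0$, and equals $\varphi$ in $\cU$. In particular $\int F\cdot\widetilde\varphi=0$. By \eqref{M} and an integration by parts,
\[
\langle M_qw,\widetilde\varphi\rangle=\langle w-K(\chi\omega)+\bP(G_qw),\varphi\rangle.
\]
Hence \eqref{weak}, applied to $\widetilde\varphi$, becomes
\begin{equation}\label{slow}
\frac d{dt}\langle w-Y,\varphi\rangle+\langle w,A\varphi\rangle=\langle N,\varphi\rangle,
\end{equation}
where
\begin{gather*}
Y=K\big(\chi(\omega-\omega_0)\big)-\bP(G_qw),\qquad Y(0)=0,\\
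\langle N,\varphi\rangle=a\big(w,\nabla^\perp(\chi\psi_\varphi)\big)-\langle(A_q-A)w,\widetilde\varphi\rangle+\langle B_q(w,\widetilde\varphi),w\rangle.
\end{gather*}
By \eqref{K}, \eqref{M} and \eqref{L3}--\eqref{H1loc},
\[
\|\bP(G_qw)\|_{\bH^1}\leq C\varepsilon,\qquad\|Y\|_{\bH^1}\leq C.
\]
The first two terms of $\langle N,\varphi\rangle$ are bounded by $C|\varphi|_{1/2}$, by \eqref{H1loc} and \eqref{Aq}. The third is bounded by $C|\varphi|_{2/3}$, by \eqref{B2}, \eqref{L3} and \eqref{sob}. Thus $|N|_{-2/3}\leq C$, and so $|e^{-tA}N|_{1/6}\leq Ct^{-5/6}$ for $t\leq1$.

Taking for $\varphi$ the eigenfunctions of $A$ in \eqref{slow}, we obtain Duhamel's formula
\[
w(t)-Y(t)=e^{-tA}u^0+\int_0^te^{-(t-s)A}N(s)\,ds-\int_0^tAe^{-(t-s)A}Y(s)\,ds.
\]
No time derivative of $Y$ appears in it. Lemma~\ref{semi} now gives $|w(t)-Y(t)-u^0|_{1/6}\leq C\varepsilon^{1/12}$. Since
\[
\chi(\omega(t)-\omega_0)=\bo(t)-\bo(0)+\chi\big(\zeta(t)-\zeta(0)\big),
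\]
we conclude from \eqref{zsmall} that
\begin{equation}\label{close}
\big|w(t)-u^0-K\big(\bo(t)-\bo(0)\big)\big|_{1/6}\leq3c_0\eta+C\varepsilon^{1/12}.
\end{equation}

\textbf{Step 4: Conclusion.}
For small $\varepsilon$, \eqref{close} improves \eqref{boot} to $|w|_{1/6}\leq C_*-1$, and \eqref{L3} gives $q\in\cB'$. By continuity and Proposition~\ref{cauchy}, the solution exists on $[0,\varepsilon]$ and all the above estimates hold there. Proposition~\ref{flows}(ii) and the identity $K\curl g=\bP g$ yield
\[
\|w(\varepsilon)-u^1\|\leq4c_0\eta+C\varepsilon^{1/12}.
\]
Finally $U(\varepsilon)=\cT_{q(\varepsilon)}w(\varepsilon)$ and $|q-q_0|\leq C\varepsilon$. Hence $\limsup_{\varepsilon\to0}\|U(\varepsilon)-u^1\|_{L^2(\Omega)}\leq c_1\eta$, with $c_1$ independent of $\eta$. As $\eta$ is arbitrary, $u^1\in\mathcal I(q_0,u^0)$.
\end{proof}

\section{Approximate controllability for the nonlinear system}\label{secapprox}

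We shall alternate the controls of Section~\ref{short} with short intervals without control. On the latter we use the following expansion.

\begin{Lemma}\label{free}
Fix a chart and a compact set $\mathcal W\subset\DA$. There exists $\tau_0>0$ with the following property. Let $\tau\leq\tau_0$, $q(0)\in\cB'$, $W\in\mathcal W$, and let $w(0)\in\bV$ satisfy $\|w(0)-W\|\leq\tau^2$. Then the solution of \eqref{abs} with $F=0$ exists on $[0,\tau]$ and
\[
\|w(t)-W-t\cX(q(0),W)\|\leq\tau\qquad(0\leq t\leq\tau).
\]
In particular $\|w(t)-W\|\leq C_{\mathcal W}\,\tau$.
\end{Lemma}

\begin{proof}
By \eqref{energy} we have $|q'|\leq C$, so the solution exists on $[0,\tau]$ for small $\tau$. Let $\sigma>0$. The set $\cX(\cB'\times\mathcal W)$ is compact in $\bH$. We can therefore pick $W_1$ with $\|W_1-\cX(q(0),W)\|\leq\sigma$ in a finite subset of $\DA$ which depends only on $\sigma$ and $\mathcal W$. Put $\overline W=W+tW_1$ and $z=w-\overline W$. By \eqref{abs} and \eqref{rey},
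\[
\frac12\frac d{dt}\langle M_qz,z\rangle+\langle A_qz,z\rangle=-\langle B_q(z,\overline W),z\rangle-\big\langle M_q\big(W_1-\cX(q,\overline W)\big),z\big\rangle.
\]
If $\tau$ is small in terms of $\sigma$, then $|\overline W|_1\leq C$ and $\|W_1-\cX(q,\overline W)\|\leq2\sigma$, with $C$ independent of $\sigma$. By \eqref{B1} and Young's inequality,
\[
\frac d{dt}\langle M_qz,z\rangle\leq C\|z\|^2+C\sigma\|z\|.
\]
Hence $\|z\|\leq C(\tau^2+\sigma\tau)$ on $[0,\tau]$. It remains to choose $\sigma$ small, and then $\tau_0$.
\end{proof}

By the continuity of $\cT_q^{-1}$, the closeness in the definition of $\mathcal I$ can be measured on $w=\cT_q^{-1}U$ in any chart containing the current position. We use this without further comment.

\begin{Proposition}\label{all}
Under \eqref{H}, we have $\mathcal I(q_0,u^0)=\bH_{q_0}$ for all $q_0\in\cQ$ and $u^0\in\bV_{q_0}$.
\end{Proposition}

\begin{proof}
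If $\cS$ is not a disc, this follows from Proposition~\ref{jump} and Lemma~\ref{kernel}. Assume that $\cS_{q_0}$ is a disc of center $c$ and radius $R$, so that $\beta_\cS\in(0,\infty]$. We obtain the missing direction from the viscous torque.

Fix a chart centered at $q_0$. Let $\varphi_0$ be a unit vector of $\cN$ and put $L(w)=\langle w,\varphi_0\rangle$. By \eqref{M},
\[
L(w)=\langle M_qw,\varphi_0\rangle=\langle\cT_qw,\cT_q\varphi_0\rangle_q.
\]
Proposition~\ref{jump}, applied at $q\in\cB$, thus shows that
\begin{equation}\label{Ljump}
\cT_qW\in\mathcal I(q,\cT_qw)\qquad\text{whenever }w\in\bV,\ W\in\bH,\ L(W)=L(w).
\end{equation}

We define two fields $e_0,e_1$ of the form $\varpi(|y-c|)(y-c)^\perp$, supported near the disc. For $e_0$, the profile $\varpi$ is smooth and equals $1$ on a neighborhood of $[0,R]$. For $e_1$, it vanishes on $[0,R)$, is smooth on $[R,\infty)$, and satisfies $\varpi'(R)=1$ and $\varpi(R)=\nu/\beta_\cS$. On the circle we have $2D(e_0)n=0$ and $2D(e_1)n=-(y-c)^\perp$. Hence both fields satisfy \eqref{BC} and belong to $\DA$. Moreover $L(e_0)\neq0$ and $L(e_1)=0$.

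Let $W=\xi e_0+\mu e_1$. Then $\langle B_q(W,W),\varphi_0\rangle=mk_W\ell_W^\perp\cdot\ell_{\varphi_0}=0$, since $\ell_W$ is a multiple of $\ell_{\varphi_0}$. By \eqref{Aform}, $\langle A_qW,\varphi_0\rangle$ equals $\mu$ times a non zero constant independent of $q$. After multiplying $e_0$ and $e_1$ by constants, we therefore have
\begin{equation}\label{torque}
L(\xi e_0+\mu e_1)=\xi,\qquad L\big(\cX(q,\xi e_0+\mu e_1)\big)=\mu.
\end{equation}

Let $u^1\in\bH$, $L_0=L(u^0)$ and $L_1=L(u^1)$. For small $t_1\in(0,1)$, put
\[
\mu=\frac{L_1-L_0}{t_1},\qquad\mathcal W=\{\xi e_0+\mu e_1:|\xi|\leq|L_0|+|L_1|+1\}.
\]
Take $\tau=t_1/j_0$, with an integer $j_0$ so large that $\tau\leq\tau_0$ and $C_{\mathcal W}\tau\leq1$ in Lemma~\ref{free}. We repeat the following two operations $j_0$ times.
\begin{itemize}
\item By \eqref{Ljump}, bring the current velocity $w$ within $\tau^2$ of $W=L(w)e_0+\mu e_1$. Do this in a time at most $\tau$, moving $q$ by at most $\tau$.
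\item Apply no control during a time $\tau$.
\end{itemize}
By Lemma~\ref{free} and \eqref{torque}, after $j$ rounds we have $|L(w)-L_0-j\tau\mu|\leq j\tau$. In particular $W$ remains in $\mathcal W$. During the second operation $\|w-W\|\leq1$. Since $e_1$ vanishes in the body, this gives $|q'|\leq C$ with $C$ independent of $t_1$. Hence $|q-q_0|\leq Ct_1$ throughout, and $q$ remains in $\cB'$ if $t_1$ is small.

At the end, the elapsed time is at most $2t_1$ and $|L(w)-L_1|\leq t_1$. A last use of \eqref{Ljump} brings $w$ as close as we wish to $u^1+(L(w)-L_1)e_0$. Letting $t_1\to0$, we get $u^1\in\mathcal I(q_0,u^0)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{approx}]
Since $\cQ$ is open, we may assume that $\overline q$ is Lipschitz. Let $\kappa$ be its Lipschitz constant. Cover its image by the interiors of finitely many balls $\cB'$ associated with charts.

We claim that the following holds for small $\tau$. From any state whose position $q_*$ is within $\tau$ of the path, and for any $b\in\R^3$ with $|b|\leq\kappa+1$, there is a controlled solution on $[0,\tau]$ such that
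\begin{equation}\label{step}
|q(t)-q_*-tb|\leq C\tau^2,
\end{equation}
where $C$ does not depend on the state, on $b$ or on $\tau$.

Indeed, in one of the charts, cut off the stream function of a rigid field to obtain $W\in\DA$ with $\dot q(W)=b$ at the position $q_*$. These fields $W$ lie in a fixed bounded subset of a three-dimensional space. By Proposition~\ref{all}, we bring $w$ within $\tau^2$ of $W$, in a time at most $\tau^2$ and moving $q$ by at most $\tau^2$. We then apply no control until time $\tau$. On this second interval Lemma~\ref{free} gives $|q'-b|\leq C\tau$, and \eqref{step} follows.

Take $\tau=T/j_0$ with $j_0$ large, and $t_j=j\tau$. Suppose that $|q(t_j)-\overline q(t_j)|\leq\tau$, which is true for $j=0$. Use \eqref{step} on $[t_j,t_{j+1}]$ with $b=(\overline q(t_{j+1})-q(t_j))/\tau$. It gives $|q(t_{j+1})-\overline q(t_{j+1})|\leq C\tau^2\leq\tau$. By induction we reach time $T-\tau$ with $|q-\overline q|\leq C\tau$ all along.

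On the last interval we use a chart centered at $q_T$ and a field $W\in\DA$, independent of $\tau$, such that $\|W-u^1\|_{L^2(\Omega)}\leq\eta/2$. We bring $w$ within $\tau^2$ of $W$ as before, and apply no control until time $T$. By Lemma~\ref{free}, $|q-q_T|+\|w(T)-W\|\leq C_W\tau$ on this interval. The theorem follows by taking $\tau$ small.
\end{proof}

\section{Null controllability for the linearized system}\label{lin}

From now on we assume \eqref{H} and take $q_0=q_T$. Controls are extended by zero outside $\cO$. We consider
\begin{equation}\label{linear}
w'+Aw=\bP v+F,\qquad w(0)=w^0,
\end{equation}
and we put $\mathcal Cw=(\ell_w,k_w)$. By Proposition~\ref{obs} and duality, there is $T_0\in(0,1]$ with the following property. For $T\leq T_0$ and $F=0$, there is a control, linear in $w^0$, such that
\begin{equation}\label{cost}
w(T)=0,\qquad\|v\|_{L^2((0,T)\times\cO)}\leq e^{T^{-5}}\|w^0\|.
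\end{equation}
We handle the source term by the method of \cite{LTT}, and the position by unique continuation as in \cite{IT,Dj}.

Fix $T\leq T_0$. Divide $(0,T)$ into consecutive intervals $I_j=(T_j,T_{j+1})$, $j\geq0$, of lengths proportional to $(3/4)^{j/5}$. Then $\gamma_j=|I_j|^{-5}$ satisfies $\gamma_{j-1}=\frac34\gamma_j$. Let $\mathcal Y$ and $\mathcal Z$ be the Banach spaces defined by the norms
\[
\|F\|_{\mathcal Y}=\sup_je^{4\gamma_j}\|F\|_{L^2(I_j;\bH)},\qquad
\|(w,v)\|_{\mathcal Z}=\sup_je^{2\gamma_j}\big(\|w\|_{\cE(I_j)}+\|v\|_{L^2(I_j\times\cO)}\big),
\]
where $w\in\cE(0,T)$. Every $(w,v)\in\mathcal Z$ satisfies $w(T)=0$.

\begin{Proposition}\label{linctrl}
There is a bounded linear map $(w^0,F,b)\mapsto(w,v)$ from $\bV\times\mathcal Y\times\R^3$ to $\mathcal Z$ such that \eqref{linear} holds and $\int_0^T\mathcal Cw\,dt=b$.
\end{Proposition}

\begin{proof}
\textbf{Step 1: The velocity.}
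On $I_j$, use the control \eqref{cost} which would steer $w(T_j)$ to zero if $F$ vanished. By linearity and maximal regularity,
\begin{gather*}
|w(T_{j+1})|_{1/2}\leq C\|F\|_{L^2(I_j;\bH)},\\
\|w\|_{\cE(I_j)}+\|v\|_{L^2(I_j\times\cO)}\leq Ce^{\gamma_j}|w(T_j)|_{1/2}+C\|F\|_{L^2(I_j;\bH)}.
\end{gather*}
Since $\gamma_j-4\gamma_{j-1}=-2\gamma_j$, we get $\|(w,v)\|_{\mathcal Z}\leq C(|w^0|_{1/2}+\|F\|_{\mathcal Y})$.

\textbf{Step 2: The position.}
Let $w^0=0$, $F=0$ and $T'=T/3$. We claim that the pairs $(w(T'),\int_0^{T'}\mathcal Cw)$ are dense in $\bH\times\R^3$ as $v$ varies. Let $(\varphi_1,\xi)$ be orthogonal to all of them, and solve
\[
-\varphi'+A\varphi=\mathcal C^*\xi,\qquad\varphi(T')=\varphi_1.
\]
Then $\int_0^{T'}\int_\cO v\cdot\varphi=0$ for all $v$, so $\varphi=0$ in $(0,T')\times\cO$. The function $\curl\varphi$ solves the backward heat equation in $\cF$, so it is analytic in space, and it vanishes identically. Since $\varphi(t)\in\DA$ for $t<T'$, \eqref{uc} gives $\varphi=0$. Thus $\varphi_1=0$ and $\mathcal C^*\xi=0$. As $\mathcal C$ is onto, $\xi=0$, and the claim is proved.

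Now apply \eqref{cost} on $(T',2T')$ and no control afterwards. This changes $\int\mathcal Cw$ by at most $C\|w(T')\|$. Hence the values of $\int_0^T\mathcal Cw$, taken over the solutions which start from $0$ and satisfy $(w,v)=0$ for $t\geq2T'$, form a dense subspace of $\R^3$, that is, all of $\R^3$. Choose three such solutions corresponding to a basis. They belong to $\mathcal Z$, and we add the appropriate combination of them to the solution of Step 1.
\end{proof}

\section{Fixed point and proof of the main result}\label{fix}

For $\beta_\Omega<\infty$ and $0<\beta_\cS<\infty$, the following local result is essentially the main theorem of \cite{Dj}.

\begin{Proposition}\label{local}
Fix a chart centered at $q_T$ and $T\leq T_0$. If $r=|w^0|_{1/2}+|q^0-q_T|$ is small enough, there exist $v\in L^2((0,T)\times\cO)$ and a strong solution starting from $(q^0,\cT_{q^0}w^0)$ such that $U(T)=0$, $q(T)=q_T$ and $|q-q_T|\leq Cr$ on $[0,T]$.
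\end{Proposition}

\begin{proof}
Given a small $(w,v)\in\mathcal Z$, define $q$ by $q'=\dot q(w)$ and $q(T)=q_T$. On $I_j$ we have $|q-q_T|\leq Ce^{-2\gamma_j}\|(w,v)\|_{\mathcal Z}$, and the same bound holds for differences. Put
\begin{gather*}
F=(A-M_q^{-1}A_q)w-M_q^{-1}B_q(w,w)+(M_q^{-1}-I)\bP v,\\
b=q_T-q^0-\int_0^T\big(\dot q(w)-\mathcal Cw\big)\,dt.
\end{gather*}
By \eqref{M}--\eqref{B1}, each term of $F$ is bounded in $L^2(I_j;\bH)$ by a product of two factors of size $Ce^{-2\gamma_j}\|(w,v)\|_{\mathcal Z}$. The integrand in $b$ is quadratic as well. In the same way, on the ball of radius $\sigma$ of $\mathcal Z$, the map $(w,v)\mapsto(F,b)\in\mathcal Y\times\R^3$ is Lipschitz with constant $C\sigma$. It sends $0$ to $(0,q_T-q^0)$.

Compose this map with that of Proposition~\ref{linctrl}. For small $r$ we obtain a contraction of a ball of radius $Cr$. Its fixed point solves \eqref{abs} with force $v$, and $w(T)=0$. The relation $\int_0^T\mathcal Cw=b$ means that $\int_0^Tq'=q_T-q^0$, so $q(0)=q^0$.
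\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
After a small change of parametrization of the path, we may assume that $\overline q=q_T$ on $[T-2T_*,T]$ for some $T_*\in(0,T_0]$ with $2T_*<T$. Fix a chart centered at $q_T$, and let $\sigma>0$ be small.

By Theorem~\ref{approx}, there is a controlled solution on $[0,T-2T_*]$ with $|q-\overline q|\leq\sigma$ and $\|U(T-2T_*)\|_{L^2(\Omega)}\leq\sigma$. Continue it without control. By \eqref{energy} and Proposition~\ref{cauchy}, it exists on $[T-2T_*,T-T_*]$, and on this interval
\[
|q-q_T|\leq C\sigma,\qquad\int_{T-2T_*}^{T-T_*}|w|_{1/2}^2\,dt\leq C\sigma^2.
\]
At some time $t_2$ of the interval we thus have $|w(t_2)|_{1/2}\leq C\sigma T_*^{-1/2}$. If $\sigma$ is small, Proposition~\ref{local} applies on $[t_2,t_2+T_*]$ and brings the system to rest at $q_T$. With zero control it then stays at rest until time $T$. For $\sigma$ small enough, $|q-\overline q|\leq\eta$ on the whole of $[0,T]$.
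\end{proof}

\begin{proof}[Proof of Theorem~\ref{lions}]
All the arguments apply with $\cF=\Omega$, $\cU=\Sigma=\emptyset$, $\cT_q=M_q=I$ and $A_q=A$, the variables $q$, $\ell$, $k$ being omitted. Here $\cN=\{0\}$, so Proposition~\ref{jump} reaches every target approximately. Let the fluid evolve without control until time $T-\tau$. The last paragraph of the proof of Theorem~\ref{approx} then gives the density. The proof of Theorem~\ref{main} shows that $0$ is reached exactly.
\end{proof}

\appendix
\section{Observability estimate for the linearized system}

\begin{Proposition}\label{obs}
Assume \eqref{H}. For all sufficiently small $T>0$ and all $u\in\bH$,
\[
\|e^{-TA}u\|^2\leq e^{T^{-5}}\int_0^T\|e^{-tA}u\|_{L^2(\cO)}^2\,dt.
\]
\end{Proposition}

As in \cite{BG,Dj}, we apply a Carleman estimate to the vorticity. We do so for low frequencies only, which lets us cut off near the boundary and ignore the boundary conditions.

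We use the estimate of Fursikov and Imanuvilov \cite{FI} in the form of \cite[Lemma 1.3]{FCG}, with the parameter $\lambda$ there fixed and $s$ proportional to $T$. Let $\cO_0$ be an open disc with $\overline{\cO_0}\subset\cO$. There is a positive function $\alpha\in C^2(\overline\cF)$, equal to a constant $\alpha^*$ on $\partial\cF$, such that $\varrho=\alpha^*-\alpha$ is comparable to the distance to $\partial\cF$ and the following holds. For $T\leq1$, $\Theta(t)=T/(t(T-t))$, and every $z\in C^2([0,T]\times\overline\cF)$ vanishing on $[0,T]\times\partial\cF$,
\begin{equation}\label{carl}
\int_0^T\!\!\int_\cF e^{-\Theta\alpha}z^2\leq C\int_0^T\!\!\int_\cF e^{-\Theta\alpha}|\partial_tz-\nu\Delta z|^2+C\int_0^T\!\!\int_{\cO_0}z^2.
\end{equation}
The constant $C$ does not depend on $T$.

\begin{proof}[Proof of Proposition~\ref{obs}]
\textbf{Step 1: Low frequencies, away from the boundary.}
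Put $\Lambda=T^{-5/4}$ and $\delta=T^{2/3}$. Let $u$ be a combination of eigenfunctions of $A$ with eigenvalues at most $\Lambda$. By \eqref{sob}, every such combination satisfies
\begin{equation}\label{bern}
\|u\|_{H^k(\cF)}\leq C_k\Lambda^{k/2}\|u\|\qquad(k\geq0).
\end{equation}
Put $\mathcal J=\|e^{-tA}u\|_{L^2((0,T)\times\cO)}$ and $\omega=\curl e^{-tA}u$. Then $\partial_t\omega=\nu\Delta\omega$ in $\cF$. Apply \eqref{carl} to $z=\vartheta(\varrho/\delta)\omega$, where $\vartheta$ is smooth, vanishes near $0$ and equals $1$ on $[1,\infty)$.

The function $\partial_tz-\nu\Delta z$ is supported in $\{\varrho\leq\delta\}$, where $e^{-\Theta\alpha}\leq e^{-4(\alpha^*-\delta)/T}$. Its $L^2$ norm is at most $C\delta^{-2}\Lambda\|u\|$. By interpolation between $L^2(\cO_0)$ and $H^2(\cO_0)$, the last term of \eqref{carl} is at most $C\Lambda\|u\|\mathcal J$. Finally, for $|t-T/2|\leq T^2$ and $\varrho\geq2\delta$, we have $\Theta\leq4/T+1$ and so $e^{-\Theta\alpha}\geq e^{-\alpha^*}e^{-4(\alpha^*-2\delta)/T}$. With Young's inequality we obtain
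\[
\int_{|t-T/2|\leq T^2}\|\omega(t)\|_{L^2(\varrho\geq2\delta)}^2\,dt\leq C\delta^{-4}\Lambda^2e^{-4\delta/T}\|u\|^2+e^{C/T}\mathcal J^2.
\]
Since $\delta/T=T^{-1/3}$, for small $T$ there is $t_0\in(0,T)$ such that $u_1=e^{-t_0A}u$ satisfies
\begin{equation}\label{inner}
\|\curl u_1\|_{L^2(\varrho\geq2\delta)}+\|u_1\|_{L^2(\cO)}\leq e^{-T^{-1/3}}\|u\|+e^{C/T}\mathcal J.
\end{equation}

\textbf{Step 2: Low frequencies, up to the boundary.}
Rescale the inequality $\|f\|_{L^2(0,2)}\leq C_k(\|f\|_{L^2(1,2)}+\|f^{(k)}\|_{L^2(0,2)})$ and apply it along the normals to $\partial\cF$. With \eqref{bern}, this gives
\[
\|\curl u_1\|_{L^2(\cF)}\leq C_k\|\curl u_1\|_{L^2(\varrho\geq2\delta)}+C_k\delta^k\Lambda^{(k+1)/2}\|u_1\|.
\]
On the other hand, $\|\curl u_1\|_{H^1(\cF)}^2\leq C\Lambda^{3/2}\|u_1\|\,\|\curl u_1\|_{L^2(\cF)}$ by interpolation. Hence \eqref{uc} implies
\[
\|u_1\|\leq C\Lambda^{3/2}\|\curl u_1\|_{L^2(\cF)}+C\|u_1\|_{L^2(\cO)}.
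\]
Take $k=72$, so that $\Lambda^{3/2}\delta^k\Lambda^{(k+1)/2}=T^{1/2}$. For small $T$, the last two displayed inequalities bound $\|u_1\|$ by $C\Lambda^{3/2}$ times the left hand side of \eqref{inner}. Moreover $\|u\|\leq e^{\Lambda T}\|u_1\|=e^{T^{-1/4}}\|u_1\|$. The term $e^{-T^{-1/3}}\|u\|$ can therefore be absorbed, and
\begin{equation}\label{low}
\|u\|\leq e^{C/T}\mathcal J.
\end{equation}

\textbf{Step 3: All frequencies.}
We use the method of Lebeau and Robbiano \cite{LR} in the form given by Miller \cite{Mil}. Let $u\in\bH$ and let $t>0$ be small. Split $u$ at the eigenvalue $t^{-6}$. Apply \eqref{low} to the low frequency part on the interval $(t-t^{24/5},t)$. On this interval the high frequency part has norm at most $e^{-t^{-5}/2}\|u\|$. Thus
\[
\|e^{-tA}u\|^2\leq e^{Ct^{-24/5}}\Big(\int_0^t\|e^{-sA}u\|_{L^2(\cO)}^2\,ds+e^{-t^{-5}}\|u\|^2\Big).
\]
Put $\mu(t)=e^{-t^{-5}/32}$, so that $\mu(t/2)=e^{-t^{-5}}$. Replacing $u$ by $e^{-tA}u$, we get for small $t$
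\[
\mu(t)\|e^{-2tA}u\|^2-\mu(t/2)\|e^{-tA}u\|^2\leq\int_t^{2t}\|e^{-sA}u\|_{L^2(\cO)}^2\,ds.
\]
Summing over $t=2^{-j}T$, $j\geq1$, completes the proof.
\end{proof}

\end{document}
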